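\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{theorem}{Theorem}[section]
\def\R{\mathbb R}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\osc}{ess\,osc}

\title{The energy exponent of a buckled spherical shell\\ via polyhedral approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction and set up}

The elastic energy per unit thickness of a thin spherical shell
$\mathcal S_h=\{x\in\R^3:\ ||x|-1|<h/2\}$ is modelled by the functional
\begin{equation}\label{energy}
I_h[\Phi]=\frac1h\int\limits_{\mathcal S_h}\dist^2(\nabla\Phi,SO(3))\,dx .
\end{equation}
A shell that is poked or deflated develops a dimple. The study of such states goes back to von K\'arm\'an and Tsien \cite{KT}, and a basic question is how much energy a dimple of depth $d\gg h$ must carry.

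The classical answer is due to Pogorelov \cite{Pog}, see also \cite[\S15]{LL}. One reflects a spherical cap in the plane of its boundary and smooths the circular crease. The inverted cap costs only $h^2d$, while the crease costs
\begin{equation}\label{Pogorelov}
I_h\sim h^{3/2}d^{3/2}.
\end{equation}
This law predicts that the energy barrier against buckling under a small pressure $p$ is of order $p^{-3}$. Refined asymptotics for axisymmetric states can be found in \cite{GMV,BK}.

It is known from experiments and computations that deep dimples become polygonal \cite{PR,VM,KK}. To our knowledge, it has remained open whether giving up the symmetry changes the exponents in \eqref{Pogorelov}, and what the true exponents are.

The closest rigorous results concern sheets of zero Gaussian curvature. For an indented cone, Conti, Olbermann and Tobasco \cite{COT} proved that axisymmetric states cost $h^{3/2}$, whereas an inverted pyramid costs at most $h^{5/3}$. The exponent $5/3$ comes from smoothing straight folds \cite{Ven,CM}. For crumpled flat sheets an upper bound $h^{2-\varepsilon}$ has appeared very recently \cite{flat1}, see also \cite{flat2}.\footnote{We know \cite{flat1} only through its citation in \cite{flat2}. Neither paper is used below, and we claim no priority for any part of our construction in the flat case.}

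For the sphere the question is tied to the rigidity of convex surfaces. By a theorem of Hornung and Vel\v ci\'c \cite{HV}, a $W^2_2$ isometric immersion of a smooth metric of positive curvature is smooth. Hence the sphere is rigid in $W_2^2$. On the other hand, it is flexible in $C^1$ by the Nash--Kuiper theorem \cite{Nash,Kuiper}. The H\"older refinements of that theorem in \cite{CDS,CHI} give less than $4/3$ derivatives, and Pogorelov's reflection has less than $3/2$ derivatives in $L_2$.

Here we determine the exponent. We prove that the least energy of a dimple of depth $d$ satisfies, for every $\varepsilon>0$,
\begin{equation}\label{main}
c\,h^2d\le\inf I_h\le C_\varepsilon\,h^{2-\varepsilon}d ,
\end{equation}
see Theorem \ref{T:shell}. Thus \eqref{Pogorelov} is not the minimal energy: up to the factor $h^{-\varepsilon}$, the rim costs no more than the inverted cap. The upper bound is realized by injective deformations.

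The reason is geometric. Every strictly short embedding of a closed surface, with an arbitrary smooth metric, is a uniform limit of isometric embeddings of class $W_2^{1+\kappa}$, for any $\kappa<1$ (Theorem \ref{T:embedding}). By \cite{HV}, this range is sharp.

Each step of the construction begins with a polyhedral surface in the spirit of Zalgaller and Burago \cite{Z,BZ}. Its edges are rounded by \emph{cylinders}, so that stretching arises only near the vertices. Each vertex is locally an extreme point of the surface, and pressing it in by a contraction of $\R^3$ removes the stretching. The metric error is then concentrated near points rather than near curves. The curvature of the metric is absorbed in a small reserve of length, which we keep at each step.

Section \ref{S:aux} fixes the notation and collects three lemmata. The iteration is carried out in Section \ref{S:iteration}. In Section \ref{S:dimples} we construct embeddings and dimples and prove \eqref{main}.

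Section \ref{S:shallow} treats the shallow shell model. There we show that axial symmetry forces Pogorelov's exponent, and that without symmetry the energy barrier is $p^{-1+o(1)}$. The Appendix contains the proofs of two technical lemmata.

\section{Auxiliary statements}\label{S:aux}

Let $(M,g)$ be a smooth closed oriented surface. We fix a smooth isometric embedding of $M$ into some $\R^N$ and regard the gradient of a Lipschitz map $Y:M\to\R^3$ as a $3\times N$ matrix. The {\bf defect} of $Y$ is the quadratic form
\[
D[Y](\xi)=|\xi|^2-|\nabla Y\,\xi|^2,\qquad \xi\in TM .
\]
We call $Y$ {\bf isometric} if $D[Y]=0$ a.e., and {\bf strictly short} if $D[Y]>0$. Geodesic balls are denoted by $B(x,r)$, and $e(u)$ is the symmetric gradient of a planar vector field.

By the {\bf chart of scale $\ell$} at $x$ we mean normal coordinates at $x$ divided by $\ell$. When we use it, lengths in $\R^3$ are divided by $\ell$ as well. On any fixed ball the metric in this chart is $I+O(\ell^2)$. Two charts of comparable scales with centers at distance $O(\ell)$ differ by a similarity up to $O(\ell^2)$. Both estimates hold in every $C^k$.

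Let $\Omega\subset M$ be open, let $Y:M\to\R^3$ be Lipschitz, and let $s$, $r$ be positive locally Lipschitz functions in $\Omega$. We call $(\Omega,Y,s,r)$ a {\bf $\Lambda$-state} if in $\Omega$
\begin{gather}
B(x,2r(x))\subset\Omega,\qquad |\nabla r|\le\frac14,\qquad |\nabla s|\le\frac s{4r};\label{S1}\\
\osc_{B(x,r(x))}\nabla Y\le s(x);\label{S2}\\
\Lambda^{-1}s^2g\le D[Y]\le\Lambda s^2g\quad\mbox{a.e.}\label{S3}
\end{gather}
Thus $s^2$ is the size of the defect and $r$ is the local length scale. By \eqref{S1}, both functions vary by a bounded factor in $B(x,2r(x))$.

Until Subsection \ref{ss:iteration}, $c$ and $C$ denote small and large positive constants. They depend only on $M$, $\Lambda$ and, once it appears, the exponent $\beta$.

\begin{lemma}\label{L:smooth}
Let $(\Omega,Y,s,r)$ be a $\Lambda$-state with $s\le c$ and $r\le cs$. Then there is $Y_*\in C^\infty(\Omega;\R^3)$ such that
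\begin{gather*}
|Y_*-Y|\le Csr,\qquad |\nabla Y_*-\nabla Y|\le Cs,\qquad |\nabla^2Y_*|\le Cs/r,\\
C^{-1}s^2g\le D[Y_*]\le Cs^2g,\qquad |\nabla D[Y_*]|\le Cs^2/r .
\end{gather*}
\end{lemma}

We put $A=s^{-2}D[Y_*]$ and write $|\xi|_A^2=A(\xi)$. The next lemma provides a net in which no four nearby points are close to one $A$-circle. Such ``protected'' nets are a standard tool in computational geometry \cite{BDG}.

\begin{lemma}\label{L:net}
For every $R_0\ge10$ there is $c_0=c_0(M,\Lambda,R_0)>0$ with the following property. For all $\mu\le\mu_0(M,\Lambda,R_0)$ there is a set $\mathcal X\subset\Omega$ such that, in the ball of radius $R_0$ of the chart of scale $\mu r(x)$ at any $x\in\Omega$,
\begin{enumerate}
\item $\mathcal X$ is $\frac12$-separated and meets every disc of radius $2$;
\item for any four distinct points $X_i\in\mathcal X$, the $4\times4$ determinant with rows $(1,X_i,|X_i|^2_{A(x)})$ has modulus at least $c_0$.
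\end{enumerate}
\end{lemma}

We postpone the proofs of these two lemmata to the Appendix. The third one rounds a corner without changing lengths.

\begin{lemma}\label{L:profile}
Let $\Gamma_0(t)=(t\cos\gamma,|t|\sin\gamma)$ with $|\gamma|$ small. There is a unit speed $C^{1,1}$ curve $\Gamma$, equal to $\Gamma_0$ for $|t|\ge1$, such that $|\Gamma''|\le C|\gamma|$ and both $\Gamma-\Gamma_0$ and $\Gamma'-\Gamma_0'$ have the form $(O(\gamma^2),O(\gamma))$.
\end{lemma}

\begin{proof}
Let $\gamma\ne0$. On $[-1,1]$ put $\Gamma'=(\cos\gamma\Theta,\sin\gamma\Theta)$, where $\Theta(t)=t+bt(1-t^2)$, and let $\Gamma(-1)=\Gamma_0(-1)$. Since $\Theta$ is odd, the condition $\Gamma(1)=\Gamma_0(1)$ reduces to
$\int_{-1}^1(\cos\gamma\Theta-\cos\gamma)\,dt=0$.
This integral is positive for $b=0$. For $b=4$ we have $\int_{-1}^1\Theta^2dt>2$, so it is negative when $\gamma$ is small. Hence it vanishes for some $b\in(0,4)$, and the estimates follow from the formula for $\Gamma'$.
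\end{proof}

\section{Isometric maps with almost two derivatives}\label{S:iteration}

\subsection{The model polyhedron}

We begin with a planar problem. Let $A$ be a constant form, $C^{-1}I\le A\le CI$, and let $\mathcal X\subset\R^2$ have the two properties listed in Lemma \ref{L:net}. Consider the Voronoi diagram of $\mathcal X$ in the metric $A$. Its cells have bounded diameters. By the determinant condition, each of its vertices has exactly three nearest points of $\mathcal X$, and the lengths of its edges are bounded from below.

All constructions in this subsection are local. We fix $R_0$ so large that the part of $\mathcal X$ in the ball of radius $R_0$ determines them in the cell of the origin and in several surrounding layers of cells.

To certain points $q$ we shall assign a vector $U_q\in\R^2$ and a height $z_q\in\R$. A pair $q,q'$ is called {\bf tight} if
\begin{equation}\label{tight}
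2(U_q-U_{q'})\cdot(q-q')+(z_q-z_{q'})^2=|q-q'|_A^2 .
\end{equation}
After a linear change of variables, under which $U$ transforms as a covector, we may assume $A=I$.

At a point $X\in\mathcal X$ we put $U=0$, $z=0$. At a Voronoi vertex $O$ we put $U=0$, $z=\dist(O,\mathcal X)$. Then $O$ forms tight pairs with its three nearest points $X_i$. Regarded as three equations for $(U_O,z_O)$, these relations have a nondegenerate Jacobi matrix, with rows $2(O-X_i,z_O)$.

Next, let $OO'$ be the Voronoi edge between the cells of $X$ and $X'$. Choose coordinates in which
\[
X=(-a,0),\quad X'=(a,0),\quad O=(0,b),\quad O'=(0,b'),\qquad b'<b .
\]
We look for a point $P=(0,t)$ and for $U_P=(U_1,U_2)$, $z_P=z$ such that $P$ forms tight pairs with all four points. With $m=t-U_2$, invertible linear combinations of the four equations \eqref{tight} give
\begin{equation}\label{kite}
U_1=0,\qquad z_Oz-bm=a^2,\qquad z_{O'}z-b'm=a^2,\qquad U_2^2=a^2+m^2-z^2 .
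\end{equation}
Write $b=a\sinh(\omega+\vartheta)$ and $b'=a\sinh(\omega-\vartheta)$, $\vartheta>0$. Then \eqref{kite} has two solutions,
\[
z=a\,\frac{\cosh\omega}{\cosh\vartheta},\qquad m=a\,\frac{\sinh\omega}{\cosh\vartheta},\qquad U_2=\pm a\tanh\vartheta .
\]
Both are nondegenerate, since the first three equations form an invertible linear system and $U_2\neq0$. The corresponding values $t_-<t_+$ satisfy
\[
b-t_+=(z_O-a)\tanh\vartheta,\qquad t_--b'=(z_{O'}-a)\tanh\vartheta .
\]
We allow the sign ``plus'' if $|b|\ge(b-b')/4$, and the sign ``minus'' if $|b'|\ge(b-b')/4$. At least one of these inequalities holds even with $2$ in place of $4$. For an allowed sign, $P$ lies strictly between $O$ and $O'$.

Fix an allowed sign for each Voronoi edge. The triangles $XOP$, $XO'P$, $X'OP$, $X'O'P$ form the {\bf model triangulation}. All its edges are tight. Therefore the piecewise affine interpolants $U$ and $z$ satisfy
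\begin{equation}\label{model}
2e(U)+\nabla z\otimes\nabla z=I .
\end{equation}

The following property is an infinitesimal form of Fenchel's theorem on closed spherical curves of length $2\pi$, cf.\ \cite{Fen}.

\begin{lemma}\label{L:pointed}
For every vertex $q$ of the model triangulation there are a sign and a vector $l$ such that on the star of $q$
\begin{equation}\label{pointed}
\pm\big(z(x)-z_q-l\cdot(x-q)\big)>0,\qquad x\ne q .
\end{equation}
\end{lemma}

\begin{proof}
For $q\in\mathcal X$ we take $l=0$, since all neighboring heights are positive.

For the other vertices, move $q$ to the origin, subtract $U_q$ and $z_q$, and extend $U$, $z$ from the star by homogeneity. In polar coordinates $(\varrho,\phi)$ write $z=\varrho f(\phi)$ and $U-x/2=\varrho\,(f_1e_\varrho+f_2e_\phi)$. Then \eqref{model} gives $2f_1=-f^2$ and $2(f_1+f_2')=-f'^2$, whence
\begin{equation}\label{zero-curv}
\int_0^{2\pi}(f'^2-f^2)\,d\phi=0 .
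\end{equation}

Suppose that \eqref{pointed} fails. Then the origin lies in the convex hull of the curve $(\cos\phi,\sin\phi,f(\phi))$. The curve is connected, so by Fenchel's refinement of the Carath\'eodory theorem the origin is a convex combination of at most three of its points. Subtracting a linear function from $z$ does not affect \eqref{zero-curv}, and in this way we can make $f$ vanish at these points.

They divide the circle into arcs of length at most $\pi$. By Wirtinger's inequality the integral in \eqref{zero-curv} is nonnegative on each arc, so it vanishes on each. The case of equality shows that $z$ is linear on two closed half-planes with a common boundary line $L$. Integrating \eqref{model} along segments, we see that any two points of the same closed half-plane form a tight pair.

If $q=O$, two of the three points $X_i$ lie in the same closed half-plane. But no pair of points of $\mathcal X$ is tight.

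If $q=P$, then for the same reason $X$ and $X'$ lie strictly on opposite sides of $L$, and $z$ is not linear. Hence both rays of $L$ follow edges of the triangulation, and so $L$ is the line $OO'$. But the pair $O,O'$ is not tight, since $|z_O-z_{O'}|<b-b'$.
\end{proof}

\begin{remark}\label{R:compact}
The possible local configurations of $A$, $\mathcal X$ and the allowed signs form a compact set, with finitely many combinatorial types. Consequently, the sides and angles of the triangles are bounded from below, and the inverses of the Jacobi matrices above are bounded. Likewise, \eqref{pointed} holds with $|l|\le C$ and with $c|x-q|$ on the right-hand side. None of these bounds depends on $\mu$.
\end{remark}

\subsection{Polyhedral approximation}

Now we transplant the model to $M$ and remove all but a prescribed fraction $\theta$ of the defect. It is essential that the constants do not depend on $\theta$.

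\begin{lemma}\label{L:polyhedron}
Let $0<\theta\le c$, and let $(\Omega,Y,s,r)$ be a $\Lambda$-state with $s\le c$ and $r^2\le c\,\theta s^2$. There are a locally finite triangulation of $\Omega$ with vertex set $\mathcal V$ and a continuous map $Y_1:\Omega\to\R^3$ with the following properties.
\begin{enumerate}
\item The sides of the triangles lie between $cr$ and $r/10$, and their angles are at least $c$. In a chart of scale $r$, each triangle is the image of a flat one under a map that is $O(r^2)$-close to the identity in $C^1$. The composition of $Y_1$ with this map is affine.
\item $|Y_1-Y|\le Csr$ and $|\nabla Y_1-\nabla Y|\le Cs$.
\item $\frac34\theta s^2g\le D[Y_1]\le\frac54\theta s^2g$.
\item For every $q\in\mathcal V$ there is a unit vector $\nu$ such that on the star of $q$
\begin{equation}\label{extreme}
\nu\cdot(Y_1(x)-Y_1(q))\ge cs\dist(x,q),\qquad |\nabla(\nu\cdot Y_1)|\le Cs .
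\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Take $Y_*$ and $\mathcal X$ from Lemmata \ref{L:smooth} and \ref{L:net}. The constant $\mu$ is fixed at the end of the proof, and the $O$-terms are uniform in $\mu$.

Consider the chart of scale $\ell=\mu r(x)$ at a point $x$, and freeze $s=s(x)$, $A=A(x)$. Choose Euclidean coordinates in $\R^3$ in which $Y_*(0)=0$, $\nabla Y_*(0)=((I-s^2A)^{1/2},0)$, and the third axis is the oriented normal. The second derivatives of $Y_*$ are $O(\mu s)$. Their scalar products with the first derivatives are linear combinations of first derivatives of $g-D[Y_*]$, so they are $O(\mu s^2)$. Hence for $|y|\le R_0$
\begin{equation}\label{frozen}
Y_*(y)=\Big(y-\tfrac12s^2Ay+O\big((\mu+s^2)s^2\big),\ O(\mu s)\Big).
\end{equation}

We seek the images of the vertices in the form $Y_1(q)=Y_*(q)+(s^2U_q,sz_q)$. On each edge we impose the condition
\begin{equation}\label{length}
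|Y_1(q)-Y_1(q')|^2=\big(1-\theta s(q)s(q')\big)\dist^2(q,q'),
\end{equation}
which does not depend on the chart. By \eqref{frozen}, after division by $s^2$ it becomes \eqref{tight} with a continuous error of size $O(\epsilon)$ on bounded sets, where
\[
\epsilon=\mu+s^2+\theta+\ell^2/s^2 .
\]

Passing to a chart at distance $O(\ell)$ changes $A$, $s$ and $\ell$ by a relative amount $O(\mu)$, and tilts the normal by $O(\mu s)$. So, apart from the rotation of the chart, it changes $(q,U_q,z_q)$ by $O(\epsilon)$. By the determinant condition in Lemma \ref{L:net}, the triples of points of $\mathcal X$ with an empty circumscribed $A$-circle are the same in both charts. Thus the combinatorics of the Voronoi diagram is well defined on $\Omega$.

For each such triple we use the chart at one of its points. We take $O$ to be the $A$-circumcenter and solve the three equations \eqref{length} for $(U_O,z_O)$.

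After that, for each Voronoi edge we use the chart at one of the points $X,X'$, and choose a sign that is allowed with $2$ in place of $4$. This sign remains allowed in the neighboring charts. We solve the four equations \eqref{length} for $(t,U_P,z_P)$.

A nondegenerate zero persists under a small continuous perturbation, by Brouwer's theorem. So, by Remark \ref{R:compact}, all these systems have solutions at distance $O(\epsilon)$ from the model ones.

To each triple of vertices that spans a model triangle we attach the nearest point projection to $M$ of its convex hull in $\R^N$. We define $Y_1$ to be affine on that convex hull. In our chart the resulting parametrization of the curved triangle is affine up to $O(\ell^2)$ in $C^1$. These parametrizations agree on common edges and are Lipschitz-close to the model ones. Hence the curved triangles form a triangulation, and claims 1 and 2 follow.

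A quadratic form is determined by its values on the three sides of a triangle. So \eqref{length} and the lower bound on the angles give
\[
D[Y_1]=\theta s^2g+O(\mu\theta s^2+\ell^2),
\]
which implies claim 3. Finally, \eqref{extreme} follows from the uniform version of \eqref{pointed}, with $\nu$ proportional to $\pm(-sl,1)$. It remains to fix first $\mu$ and then $c$ so small that all the errors above are admissible.
\end{proof}

\subsection{Rounding of the edges}

Fix $\beta\ge1$. Given small parameters $\sigma$, $\delta$, $\theta$ and the set $\mathcal V$ from Lemma \ref{L:polyhedron}, we define
\begin{equation}\label{weights}
\rho=\frac{\dist(\cdot,\mathcal V)}r\le\frac12,\qquad \psi=\sigma\Big(1+\frac\rho\delta\Big)^{-\beta},\qquad \tau=\sqrt{\theta+\psi},
\end{equation}
and
\begin{equation}\label{new}
\Omega'=\Omega\setminus\mathcal V,\qquad s'=\tau s,\qquad r'=c_1\sigma\tau\min\{\rho,\delta\}\,r .
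\end{equation}

\begin{lemma}\label{L:step}
There are constants $c,c_1\in(0,\frac18)$ and $C_1\ge2$, depending only on $M$, $\Lambda$, $\beta$, with the following property. Let $\sigma,\delta,\theta\in(0,c]$, $\delta^\beta\le\theta$, and let $(\Omega,Y,s,r)$ be a $\Lambda$-state with $s\le c$, $r^2\le c\,\theta s^2$. Then there is a Lipschitz map $Y'$, equal to $Y$ outside $\Omega$, such that
\begin{gather}
|Y'-Y|\le C_1sr,\qquad |\nabla Y'-\nabla Y|\le C_1s,\label{close}\\
\big(\tfrac12\theta+C_1^{-1}\psi\big)s^2g\le D[Y']\le(2\theta+C_1\psi)s^2g,\label{defect}
\end{gather}
and $(\Omega',Y',s',r')$ satisfies \eqref{S1} and \eqref{S2}.
\end{lemma}

\begin{proof}
1. \emph{Edges.} Consider the images under $Y_1$ of two adjacent triangles. In suitable coordinates in $\R^3=\R\times\R^2$ they are parametrized isometrically by $(y_1,y_2)\mapsto(y_1,\Gamma_0(y_2))$, where $\Gamma_0$ is the corner from Lemma \ref{L:profile} with $|\gamma|\le Cs$. The common edge is $\{0\le y_1\le L,\ y_2=0\}$.

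Let $r_e$ be the value of $r$ at one end of the edge. Let $\alpha=c_2\sigma$, with $c_2$ chosen below, and put
\[
\lambda(y_1)=\alpha\min\{y_1,\ L-y_1,\ \delta r_e\}.
\]
In the strip $|y_2|<\lambda(y_1)$ we replace the parametrization by
\[
G(y_1,y_2)=\big(y_1,\ \lambda\,\Gamma(y_2/\lambda)\big).
\]
For small $\alpha$ the strips of different edges are disjoint. Call the resulting map $Y_2$. With $t=y_2/\lambda$ we have
\begin{equation}\label{gradG}
\partial_1G=\big(1,\ \lambda'(\Gamma-t\Gamma')\big),\qquad \partial_2G=(0,\Gamma').
\end{equation}
By Lemma \ref{L:profile}, both $(\Gamma-t\Gamma')\cdot\Gamma'$ and $|\Gamma-t\Gamma'|^2$ are $O(s^2)$. Therefore
\begin{equation}\label{edge-error}
|D[Y_2]-D[Y_1]|\le C\alpha s^2,\qquad\mbox{and}\qquad D[Y_2]=D[Y_1]\quad\mbox{for}\ \rho\ge C\delta ,
\end{equation}
because $\lambda$ is constant in the latter region. Moreover, $|\nabla Y_2-\nabla Y_1|\le Cs$ and $|Y_2-Y_1|\le C\alpha s\dist(\cdot,\mathcal V)$. Hence \eqref{extreme} holds for $Y_2$, with other constants.

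\medskip
2. \emph{Vertices.} Fix $q\in\mathcal V$, freeze $s=s(q)$, $r=r(q)$, and take $Y_2(q)$ as the origin. Complete $\nu$ to an orthonormal basis $e_1,e_2,\nu$ and put
\[
\nu_0=\nu,\qquad \nu_1=\nu+c_3se_1,\qquad \nu_2=\nu+c_3se_2 .
\]
For a small constant $c_3$, all three functions $\nu_j\cdot Y_2(x)$ are comparable to $s\dist(x,q)$ on the star of $q$. A vector $\zeta=\nabla Y_2\,\xi$ has length close to $|\xi|$ and satisfies $|\nu\cdot\zeta|\le Cs|\xi|$. Considering the differences $\nu_j-\nu_0$, we get
\begin{equation}\label{three}
C^{-1}s^2|\xi|^2\le\sum_{j=0}^2(\nu_j\cdot\zeta)^2\le Cs^2|\xi|^2 .
\end{equation}

Let $0\le\chi\le1$ be smooth, $\chi=1$ on $[0,c_4]$ and $\chi=0$ on $[2c_4,\infty)$. Define
\[
k(t)=\sigma\int_t^\infty\Big(1+\frac{t'}{\delta sr}\Big)^{-\beta}\chi\Big(\frac{t'}{sr}\Big)dt',\qquad
T(y)=y+\sum_{j=0}^2k(\nu_j\cdot y)\,\nu_j .
\]
On the star of $q$ we replace $Y_2$ by $T\circ Y_2$. This changes the map only in $B(q,Cc_4r)$. We fix $c_4$ so that these balls lie inside the corresponding stars and are disjoint. Doing this for every $q$, we obtain $Y'$.

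We have $\nabla T=I-H$, where $H=\sum_j|k'(\nu_j\cdot y)|\,\nu_j\otimes\nu_j$ satisfies $0\le H\le I$. Thus
\[
\zeta\cdot H\zeta\le|\zeta|^2-|\nabla T\zeta|^2\le2\,\zeta\cdot H\zeta .
\]
By \eqref{three}, the composition with $T$ increases the defect by a nonnegative form that does not exceed $C\psi s^2g$. Where $\rho\le c_4/C$, the increase is at least $C^{-1}\psi s^2g$.

For small $\delta$ this region contains the set $\{\rho\le C\delta\}$, on which $\psi\ge\sigma/C$. So for small $c_2$ half of the increase absorbs the error \eqref{edge-error}. Outside this region $\psi\le C\sigma\delta^\beta\le\theta/4$. Together with claim 3 of Lemma \ref{L:polyhedron}, this proves \eqref{defect}.

We also have
\begin{equation}\label{T-small}
|Y'-Y_2|\le Csr,\qquad |\nabla Y'-\nabla Y_2|\le C\psi s ,
\end{equation}
and \eqref{close} follows. Since $r$ tends to zero at $\partial\Omega$, the extension of $Y'$ by $Y$ is Lipschitz.

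\medskip
3. \emph{The new scale.} From \eqref{weights} we get $|\nabla\rho|\le C/r$ and $|\nabla\tau|\le C\tau/(\delta r)$. This gives \eqref{S1} for $\Omega'$, $s'$, $r'$ if $c_1$ is small.

The ball $B(x,r'(x))$ lies in the union of two adjacent triangles and meets at most one strip. Consider the unfolding $x\mapsto(y_1,y_2)$ of these triangles. On each of them, in a chart, its gradient is within $C\theta s^2$ of a constant rotation, by claims 1 and 3 of Lemma \ref{L:polyhedron}. By continuity across the edge, the two rotations differ by at most $C\theta s^2$.

In the ball we have $\lambda\ge C^{-1}\alpha\min\{\rho,\delta\}r$. So \eqref{gradG} and \eqref{T-small} yield
\[
\osc_{B(x,r')}\nabla Y'\le C\Big(\theta s^2+r+\frac{c_1}{c_2}\,\tau s+\alpha s\,\mathbf 1_{\{\rho\le C\delta\}}+\psi s\Big).
\]
The first two terms are at most $\sqrt c\,\tau s$, and the last two are at most $C\sqrt\sigma\,\tau s$. Taking $c_1$ and $c$ small, we obtain \eqref{S2}.
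\end{proof}

\subsection{The iteration}\label{ss:iteration}

Fix $\kappa\in(0,1)$. From now on the constants may depend on $\kappa$. We define the {\bf weight} of a state by
\[
\mathcal E=\int\limits_\Omega s^2r^{-2\kappa}\,dx .
\]

\begin{theorem}\label{T:iteration}
There are $\eta>0$ and $C$, depending only on $M$ and $\kappa$, with the following property. Let $(\Omega,Y_0,s,r)$ be a $4$-state of finite weight with $s\le\eta$ and $r\le\eta s$. Then there is a Lipschitz map $Y$, equal to $Y_0$ outside $\Omega$ and isometric in $\Omega$, such that
\begin{gather}
|Y-Y_0|\le Csr,\qquad|\nabla Y-\nabla Y_0|\le Cs,\label{limit-close}\\
\int\limits_\Omega\int\limits_{B(x,r(x))}\frac{|\nabla Y(x)-\nabla Y(y)|^2}{\dist(x,y)^{2+2\kappa}}\,dy\,dx\le C\mathcal E .\label{seminorm}
\end{gather}
\end{theorem}

\begin{proof}
Put $\beta=3/(1-\kappa)$. We apply Lemma \ref{L:step} alternately in two ways.

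In a step of the {\bf first type} we have $\Lambda=4$, and we take $\sigma=c$, $\theta=\delta^\beta$, with $\delta$ to be chosen. By \eqref{defect}, the result is a $\Lambda_1$-state, where $\Lambda_1$ does not depend on $\delta$.

In a step of the {\bf second type} we have $\Lambda=\Lambda_1$. With the constants of Lemma \ref{L:step} for this $\Lambda$, we take $\delta=\theta=c$ and $\sigma=\theta/C_1$. By \eqref{defect}, the result is again a $4$-state.

Let us estimate the weights. By \eqref{new},
\[
s'^2r'^{-2\kappa}=(c_1\sigma)^{-2\kappa}F(\rho)\,s^2r^{-2\kappa},\qquad F(\rho)=\tau^{2-2\kappa}\min\{\rho,\delta\}^{-2\kappa},
\]
and $F$ is nonincreasing. We split $\Omega$ according to the nearest vertex $q$. On each part $s$ and $r$ are comparable to their values at $q$, and the balls $B(q,cr(q))$ are disjoint. Hence
\[
\mathcal E'\le C\sum_{q\in\mathcal V}s(q)^2r(q)^{2-2\kappa}\int_0^1F(t)\,t\,dt\le C\mathcal E\int_0^1F(t)\,t\,dt .
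\]
For a step of the second type this gives $\mathcal E'\le C\mathcal E$. For a step of the first type we have $\tau^2\le C(1+\rho/\delta)^{-\beta}$ when $\rho\le1$, and therefore
\[
\mathcal E'\le C\mathcal E\int_0^\infty\Big(1+\frac t\delta\Big)^{-3}\min\{t,\delta\}^{-2\kappa}\,t\,dt\le C\delta^{2-2\kappa}\mathcal E .
\]
The constants do not depend on the parameter $\delta$ of the first type. We fix it so small that two consecutive steps at least halve the weight.

In each step $s'\le s/2$ and $r'/s'\le r/s$. So for small $\eta$ the assumptions of Lemma \ref{L:step} hold at all steps. We obtain states $(\Omega_n,Y_n,s_n,r_n)$ with $\sum_n\mathcal E_n\le C\mathcal E$, and the sets $\Omega\setminus\Omega_n$ are countable.

By \eqref{close}, $Y_n$ converges in the Lipschitz norm to a map $Y$ satisfying \eqref{limit-close}, and $|\nabla Y-\nabla Y_n|\le Cs_n$. By \eqref{S3}, $Y$ is isometric in $\Omega$. By \eqref{S2}, the oscillation of $\nabla Y$ on $B(x,r_n(x))$ is at most $Cs_n(x)$.

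We split the inner integral in \eqref{seminorm} into the annuli $r_{n+1}(x)\le\dist(x,y)<r_n(x)$. Since $s_n^2\le s_{n+1}^2/\theta$, the left-hand side does not exceed
\[
C\sum_n\int\limits_\Omega s_n^2\,r_{n+1}^{-2\kappa}\,dx\le C\sum_n\mathcal E_{n+1}\le C\mathcal E .\qedhere
\]
\end{proof}

\section{Construction of embeddings and dimples}\label{S:dimples}

We first apply Theorem \ref{T:iteration} on a whole surface. Recall the Nash--Kuiper theorem \cite{Nash,Kuiper}: a smooth strictly short embedding of a closed surface into $\R^3$ is a uniform limit of $C^1$ isometric embeddings.

\begin{theorem}\label{T:embedding}
Let $\kappa\in(0,1)$. Every smooth strictly short embedding of $(M,g)$ into $\R^3$ is a uniform limit of bi-Lipschitz isometric embeddings of class $W_2^{1+\kappa}$.
\end{theorem}

\begin{proof}
Take a small constant $s$. Apply the Nash--Kuiper theorem to the metric $(1-s^2)g$, and approximate the result in $C^1$ by a smooth embedding $Y_0$. For every sufficiently small constant $r$ the quadruple $(M,Y_0,s,r)$ is a $4$-state. Theorem \ref{T:iteration} gives an isometric map $Y\in W_2^{1+\kappa}$.

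Since $|\nabla Y-\nabla Y_0|\le Cs$, the map $Y$ is bi-Lipschitz on balls of some radius independent of $r$. Since $|Y-Y_0|\le Csr$, for small $r$ it also keeps the remaining pairs of points apart.
\end{proof}

Now let $M=\mathbb S^2$. Denote by $o$ the south pole and by $K_t$ the cap $\{x\in\mathbb S^2:|x-o|<t\}$. We write $[\,\cdot\,]_\kappa$ for the Slobodetskii seminorm in $W_2^\kappa$.

\begin{lemma}\label{L:dimple}
For all small $d>0$ there is an isometric map $Y(x)=x+Z(x)$ of $\mathbb S^2$ such that
\[
|Z(x)+s^2(x)x|\le\tfrac14s^2(x),\qquad |\nabla Z|\le Cs,\qquad [\nabla Z]^2_\kappa\le Cd^{\,2-\kappa},
\]
where $s(x)=\sqrt d\,\big(1-|x-o|^2/(32d)\big)_+$ and $C$ does not depend on $d$.
\end{lemma}

\begin{proof}
Put $\Omega=K_{\sqrt{32d}}$ and $Y_0=(1-s^2)x$. We have $4|\nabla s|^2\le\frac12$, so the defect
\[
D[Y_0]=(2s^2-s^4)g-4s^2\,\nabla s\otimes\nabla s
\]
lies between $s^2g$ and $2s^2g$. The second derivatives of $Y_0$ are bounded uniformly in $d$. Hence $r=\eta_1s$, with a small constant $\eta_1$, defines a $4$-state of weight at most $Cd^{\,2-\kappa}$.

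Theorem \ref{T:iteration} gives $Y$ and the first two estimates. It also bounds the contribution to $[\nabla Z]_\kappa^2$ of the pairs with $y\in B(x,r(x))$, since the gradient of the identity map is smooth. For all other pairs with $x\in\Omega$,
\[
|\nabla Z(x)-\nabla Z(y)|\le C(s(x)+s(y))\le C\min\{\dist(x,y),\sqrt d\}.
\]
These pairs contribute at most $C|\Omega|\,d^{\,1-\kappa}$.
\end{proof}

We call $\Phi\in W^1_2(\mathcal S_h;\R^3)$ a {\bf dimple of depth $d$} if
\[
\Phi(x)=x\quad\mbox{for}\quad \frac x{|x|}\notin K_{6\sqrt d},\qquad\mbox{and}\qquad \frac1h\int\limits_{\mathcal S_h}|\Phi(x)-x|^2dx\ge d^3 .
\]
In other words, a cap of area of order $d$ is displaced by order $d$ in the mean square, as it is in Pogorelov's construction. Let $\mathcal I(h,d)$ be the infimum of \eqref{energy} over all such $\Phi$.

\begin{theorem}\label{T:shell}
For every $\varepsilon\in(0,1)$ there are $d_\varepsilon>0$ and $C_\varepsilon$ such that
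\[
c\,h^2d\le\mathcal I(h,d)\le C_\varepsilon h^{2-\varepsilon}d,\qquad 0<h\le d\le d_\varepsilon ,
\]
where $c>0$ is an absolute constant. The upper bound is realized by orientation preserving bi-Lipschitz deformations.
\end{theorem}

\begin{proof}
1. Take $Z$ from Lemma \ref{L:dimple} with $2\kappa=2-\varepsilon$. Let $Z_h$ be its convolution with a rotation invariant mollifier of radius $h$. This convolution commutes with infinitesimal rotations, so the usual estimates apply:
\[
\|\nabla Z_h-\nabla Z\|_{L_2}^2+h^2\|\nabla^2Z_h\|_{L_2}^2\le Ch^{2\kappa}d^{\,2-\kappa},\qquad
|\nabla Z_h|+h|\nabla^2Z_h|\le C\sqrt d .
\]
Let $x+N(x)$ be the outer unit normal of the surface $x+Z_h(x)$. Then $|N|\le C|\nabla Z_h|$ and $|\nabla N|\le C(|\nabla Z_h|+|\nabla^2Z_h|)$. For $x\in\mathbb S^2$ and $|t|<h/2$ put
\[
\Phi((1+t)x)=(1+t)x+Z_h(x)+tN(x).
\]
We have $|\nabla\Phi-I|\le C\sqrt d$, so $\Phi$ is bi-Lipschitz and preserves orientation.

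The displacement differs from $Z$ by at most $Ch\sqrt d$, while
\[
\int_{\mathbb S^2}|Z|^2\ge\frac9{16}\int_{\mathbb S^2}s^4=\frac{18\pi}5\,d^3 .
\]
Hence $\Phi$ is a dimple of depth $d$ when $d$ is small. Comparing $\nabla\Phi$ with the rotation that extends $\nabla Y$, we obtain
\[
\dist(\nabla\Phi,SO(3))\le C\big(|\nabla Z_h-\nabla Z|+h|\nabla Z_h|+h|\nabla^2Z_h|\big).
\]
Thus $I_h[\Phi]\le Ch^{2\kappa}d^{\,2-\kappa}\le Ch^{2-\varepsilon}d$.

\medskip
2. We use the rigidity theorem of Friesecke, James and M\"uller \cite{FJM}: in a bounded Lipschitz domain, the $L_2$ distance of $\nabla\Phi$ from a suitable constant rotation is at most $C\|\dist(\nabla\Phi,SO(3))\|_{L_2}$. The constant is scale invariant and is uniform for uniformly bi-Lipschitz images of a cube.

Let $\Phi$ be any dimple. Average $\nabla\Phi$ over the thickness and mollify the result at scale $h$. This gives a matrix field $Q$ on $\mathbb S^2$. Applying the rigidity theorem to pieces of the shell of diameter comparable to $h$ and summing, we get
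\begin{equation}\label{FJM}
\frac1h\int\limits_{\mathcal S_h}|\nabla\Phi-Q|^2dx+h^2\int\limits_{\mathbb S^2}|\nabla Q|^2dx\le CI_h[\Phi].
\end{equation}
Outside $K_{7\sqrt d}$ we have $Q=I$. The Friedrichs inequality in this cap, applied to $Q-I$ and then to $\Phi(x)-x$, gives
\[
d^3\le Cd\,\Big(1+\frac d{h^2}\Big)I_h[\Phi],
\]
and the lower bound follows.
\end{proof}

\begin{remark}
One cannot take $\varepsilon=0$. Indeed, suppose that $\mathcal I(h,d)\le Ch^2$ for a fixed $d$ and a sequence $h\to0$. By \eqref{FJM}, the limit of almost minimizers is a $W^2_2$ isometric immersion of $\mathbb S^2$ that equals the identity outside a cap, but not everywhere. This contradicts \cite{HV} and Liebmann's theorem. So $h^{-2}\mathcal I(h,d)\to\infty$, more slowly than any power of $1/h$. We do not determine the rate.
\end{remark}

\section{Shallow shells: axial symmetry and the energy barrier}\label{S:shallow}

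In shallow shell theory the unknown is the inward deflection $v\in W^2_2(\R^2)$, measured in units of the thickness. The energy is $E[v]=S[v]+B[v]$, where
\[
S[v]=\inf_{u\in W^1_{2,\rm loc}}\int\limits_{\R^2}\Big|e(u)-vI+\frac12\nabla v\otimes\nabla v\Big|^2dx,\qquad
B[v]=\int\limits_{\R^2}|\nabla^2v|^2dx .
\]
Under an external pressure $p$ one considers
\[
F_p[v]=E[v]-pV[v],\qquad V[v]=\frac14\int\limits_{\R^2}|\nabla v|^2dx .
\]
For an inextensional deformation with compact support, $V[v]$ equals the lost volume $\int v\,dx$. In these units the classical buckling pressure is $p=8$. By the Fourier transform,
\begin{equation}\label{stretch}
S[v]=\|\Sigma\|_{L_2}^2,\qquad \Sigma=v+\Delta^{-1}\det\nabla^2v,\qquad \|\Sigma-v\|_{L_2}\le\tfrac12\|\nabla v\|_{L_4}^2 .
\end{equation}

\begin{lemma}\label{L:lower}
\begin{enumerate}
\item For every $v$ we have $V[v]+\|v\|_{L_\infty}^2\le C(E[v]+E[v]^2)$.
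\item For radial $v$ we have $V[v]\le C(E[v]+E[v]^{4/3})$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. Both $V$ and $\|v\|^2_{L_\infty}$ are at most $C\|v\|_{L_2}\sqrt B$. By \eqref{stretch} and the Ladyzhenskaya inequality, $\|v\|_{L_2}\le\sqrt S+C\sqrt{VB}$. Thus
\[
V+\|v\|_{L_\infty}^2\le C\sqrt{SB}+CB\sqrt V,
\]
and we conclude by the Young inequality.

\medskip
2. We use the two-well argument of \cite{COT}. Put $t=|x|$ and $f=1+v'/t$. Then
\[
\Sigma'=\frac t2(f^2-1),\qquad V=\frac\pi2\int_0^\infty t^3(f-1)^2dt,\qquad B\ge c\int_0^\infty\big(t^3f'^2+t(f-1)^2\big)dt .
\]
For $j\ge1$ let $E_j=\int_j^{j+1}(t\Sigma^2+t^3f'^2)\,dt$, so that $\sum E_j\le CE$. The oscillation of $f$ on $[j,j+1]$ is at most $(E_j/j^3)^{1/2}$. If $\dist(f,\{\pm1\})\ge m>0$ on this interval, then $\Sigma'$ keeps its sign and $|\Sigma'|\ge jm/2$, whence $E_j\ge cj^3m^2$. Consequently,
\[
\sup_{[j,j+1]}\dist^2(f,\{\pm1\})\le CE_j/j^3 .
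\]
It follows that for $t\ge\max\{1,CE^{1/3}\}$ the function $f$ stays near one of the points $\pm1$. This point is $1$, since $V<\infty$. So this range contributes at most $CE$ to $V$. The range $1\le t\le CE^{1/3}$ contributes at most $C(E+E^{4/3})$, and the range $t\le1$ at most $CB$.
\end{proof}

\begin{lemma}\label{L:shallow}
For every $\kappa\in(0,1)$ and all small $t>0$ there is $v_t\in C_0^\infty(\R^2)$ such that
\[
S[v_t]\le Ct^{2\kappa},\qquad B[v_t]\le Ct^{2\kappa-2},\qquad c\le V[v_t]\le C,\qquad c\le v_t(0)\le C .
\]
\end{lemma}

\begin{proof}
Parametrize the cap by $\big(\sqrt d\,x,-\sqrt{1-d|x|^2}\big)$, $x\in\R^2$. Write the displacement from Lemma \ref{L:dimple} as $Z=(d^{3/2}u_d,\,d\,w_d)$. The functions $u_d$, $w_d$ are supported in a fixed disc. The functions $w_d$ are bounded in $W^1_\infty\cap W_2^{1+\kappa}$, and $w_d(0)\ge\frac34$. Also $d|\nabla u_d|^2\le C$. The condition of isometry reads
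\[
2e(u_d)+d\,\nabla u_d^T\nabla u_d+\frac{x\otimes\nabla w_d+\nabla w_d\otimes x}{\sqrt{1-d|x|^2}}+\nabla w_d\otimes\nabla w_d=0 .
\]
Hence $e(u_d)$ is bounded, and by Korn's inequality $u_d$ is bounded in $W^1_4$.

Along a sequence $d\to0$ we have $u_d\rightharpoonup u$ and $w_d\to w$ in $W^1_4$. In the limit
\[
e(u+xw)-wI+\tfrac12\nabla w\otimes\nabla w=0 .
\]
Let $v_t=(w)_t$, where $(\cdot)_t$ denotes mollification at scale $t$. Mollifying the last identity, we get
\[
S[v_t]\le\big\|(\nabla w\otimes\nabla w)_t-\nabla v_t\otimes\nabla v_t\big\|_{L_2}^2\le C\|\nabla w\|_{L_\infty}^2[\nabla w]_\kappa^2\,t^{2\kappa}.
\]
The other estimates follow from $w\in W_2^{1+\kappa}$ and $w(0)\ge\frac34$.
\end{proof}

The dilation $v^\ell(x)=\ell^2v(x/\ell)$ multiplies $S$, $B$, $V$ and $v(0)$ by $\ell^6$, $\ell^2$, $\ell^4$ and $\ell^2$, respectively.

\begin{theorem}\label{T:shallow}
For every $\varepsilon>0$ and all $V_0\ge1$, $d\ge1$,
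\[
cV_0^{1/2}\le\inf_{V[v]=V_0}E[v]\le C_\varepsilon V_0^{1/2+\varepsilon},\qquad
cd\le\inf_{v(0)=d}E[v]\le C_\varepsilon d^{1+\varepsilon}.
\]
Every radial $v$ with $V[v]=V_0$ satisfies $E[v]\ge cV_0^{3/4}$. In particular, for large $V_0$ no almost minimizer at volume $V_0$ is axisymmetric.
\end{theorem}

\begin{proof}
The lower bounds follow from Lemma \ref{L:lower}. For the upper bounds take $v_t^\ell$, where $t$ is a small multiple of $V_0^{-1/2}$ (respectively, of $d^{-1}$) and $\ell$ is fixed by the constraint. Then $\ell^2$ is comparable to $1/t$, and $E[v_t^\ell]\le Ct^{2\kappa-3}$. It remains to take $\kappa$ close to $1$.
\end{proof}

The {\bf energy barrier} $\mathcal B(p)$ is the infimum of $\max F_p$ over all continuous paths in $W^2_2(\R^2)$ that join $0$ to the set $\{F_p<0\}$. Let $\mathcal B_{\rm rad}(p)$ be the same quantity for paths of radial functions.

\begin{theorem}\label{T:barrier}
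For every $\varepsilon>0$ and all sufficiently small $p>0$,
\[
cp^{-1}\le\mathcal B(p)\le C_\varepsilon p^{-1-\varepsilon},\qquad \mathcal B_{\rm rad}(p)\ge cp^{-3}.
\]
\end{theorem}

\begin{proof}
By Lemma \ref{L:lower}, $F_p\ge c\min\{V,V^{1/2}\}-pV$. So every admissible path passes through the level $V=(c/2p)^2$, where $F_p\ge c^2/(4p)$. For radial paths we replace $V^{1/2}$ by $V^{3/4}$ and use the level $V=(c/2p)^4$.

For the upper bound let $\kappa>\frac12$, and consider the path $\ell\mapsto v_t^\ell$. Writing $S$, $B$, $V$ for the values at $v_t$, we have
\[
F_p[v_t^\ell]=\ell^2B-p\,\ell^4V+\ell^6S .
\]
Since $SB\le Ct^{4\kappa-2}$, we have $4SB<p^2V^2$ if $t$ is a small multiple of $p^{1/(2\kappa-1)}$. Then $F_p<0$ at $\ell^2=2B/(pV)$. Up to that point
\[
F_p\le\frac{4B^2}{pV}\le Cp^{-1}t^{4\kappa-4}.
\]
For $\kappa$ close to $1$ this is at most $Cp^{-1-\varepsilon}$.
\end{proof}

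\begin{remark}
The constants $C_\varepsilon$ given by the construction are large. Our results concern the asymptotics of infima. They do not say which state a shell of moderate thickness reaches in an experiment.
\end{remark}

\section{Appendix}

\subsection{Proof of Lemma \ref{L:smooth}}

We work in the unit ball of the chart of scale $r=r(x_0)$ at a point $x_0$, and freeze $s=s(x_0)$. By \eqref{S2} and \eqref{S3}, $\nabla Y$ is within $Cs$ of a linear isometry. So after a rigid motion of $\R^3$
\[
Y=(x+s^2u,\ sw),\qquad u(0)=0,\quad w(0)=0,\qquad s|\nabla u|+|\nabla w|\le C .
\]
In these variables
\begin{equation}\label{normal-form}
2e(u)+\nabla w\otimes\nabla w=-s^{-2}D[Y]-s^2\nabla u^T\nabla u+O(r^2/s^2),
\end{equation}
where the last term comes from $g$ and is small in every $C^k$.

In particular, $|e(u)|\le C$. By Korn's inequality there is a constant skew-symmetric matrix $W$ with $|W|\le C/s$ and $\|\nabla u-W\|_{L_4}\le C$. We rotate the horizontal plane by $\exp(-s^2W)$. Since $\exp(-s^2W)(I+s^2W)=I+O(s^2)$, after this rotation $u$ is bounded in $W^1_4$. Identity \eqref{normal-form} still holds, and its right-hand side is at most $-C^{-1}I$.

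Cover $\Omega$ by balls $B(x_k,r(x_k)/100)$ whose doubles have bounded overlap. Let $\varphi_k$ be a partition of unity subordinate to the doubles, with $|\nabla^j\varphi_k|\le C_jr(x_k)^{-j}$. Let $J_k$ be the convolution, in normal coordinates at $x_k$, with a radial mollifier of radius $\lambda r(x_k)$. We put
\[
J=\sum_k\varphi_kJ_k,\qquad Y_*=JY .
\]
The operator $J$ is positive and preserves constants. Near the origin of our chart it reproduces the coordinate functions up to $O(r^2)$ in $C^3$. By the embedding $W^1_4\subset C^{1/2}$, for $f$ bounded in $W^1_4$ we have there
\[
\|Jf\|_{C^3}\le C_\lambda,\qquad |\nabla Jf-J\nabla f|\le C\lambda^{1/2}+C_\lambda r^2 .
\]
Thus $Y_*=(x+s^2u_*,sw_*)$, where $u_*=Ju+O(r^2/s^2)$ and $w_*=Jw$ are bounded in $C^3$. By Jensen's inequality,
\[
2e(u_*)+\nabla w_*\otimes\nabla w_*\le J\big(2e(u)+\nabla w\otimes\nabla w\big)+\big(C\lambda^{1/2}+C_\lambda r^2/s^2\big)I .
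\]
We fix a small $\lambda$ and then take $c$ small. Then the right-hand side is at most $-(2C)^{-1}I$, and $s^2|\nabla u_*|^2$ is negligible in comparison. All the estimates at $x_0$ now follow from the bounds on $u_*$, $w_*$ and from \eqref{normal-form} written for $Y_*$.
\hfill$\square$

\subsection{Proof of Lemma \ref{L:net}}

Put $\ell=\mu r$. Take a maximal set $\{x_k\}\subset\Omega$ with $\dist(x_j,x_k)\ge\max\{\ell(x_j),\ell(x_k)\}$ for $j\neq k$. For small $\mu$, any choice of points $X_k\in B(x_k,\ell(x_k)/10)$ has the first property.

We choose these points successively. In the chart of scale $\ell(x_k)$ at $x_k$, the ball of radius $3R_0$ contains a bounded number of triples of points already chosen. For each triple, the determinant formed with $A(x_k)$ is a polynomial of degree at most two in the fourth point. It is not identically zero: its zero set is the $A$-circle or the line through the triple.

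These polynomials range over a compact family. So for small $c_0$ the sets where their moduli are at most $2c_0$ do not cover the disc of radius $1/10$. We choose $X_k$ outside all these sets.

The determinant is invariant under translations. Passing to the chart and to the form $A$ at another point within distance $CR_0\ell$ changes it by $O(\mu)$. Hence the second property holds for small $\mu$.
\hfill$\square$

\begin{thebibliography}{99}
\small

\bibitem{BK} L.~Baumgarten, J.~Kierfeld, Shallow shell theory of the buckling energy barrier: from the Pogorelov state to softening and imperfection sensitivity close to the buckling pressure, Phys. Rev. E 99 (2019), 022803; arXiv:1808.10183.

\bibitem{BDG} J.-D.~Boissonnat, R.~Dyer, A.~Ghosh, Delaunay triangulation of manifolds, Found. Comput. Math. 18 (2018), 399--431.

\bibitem{BZ} Yu.D.~Burago, V.A.~Zalgaller, Isometric piecewise linear immersions of two-dimensional manifolds with polyhedral metrics into $\R^3$, St. Petersburg Math. J. 7 (1996), 369--385.

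\bibitem{CHI} W.~Cao, J.~Hirsch, D.~Inauen, On the Nash--Kuiper theorem and the Onsager conjecture, preprint (2025).

\bibitem{CDS} S.~Conti, C.~De Lellis, L.~Sz\'ekelyhidi Jr., $h$-principle and rigidity for $C^{1,\alpha}$ isometric embeddings, in: Nonlinear Partial Differential Equations, Abel Symp. 7, Springer, 2012, 83--116.

\bibitem{CM} S.~Conti, F.~Maggi, Confining thin elastic sheets and folding paper, Arch. Ration. Mech. Anal. 187 (2008), 1--48.

\bibitem{COT} S.~Conti, H.~Olbermann, I.~Tobasco, Symmetry breaking in indented elastic cones, Math. Models Methods Appl. Sci. 27 (2017), 291--321; arXiv:1512.07029.

\bibitem{Fen} W.~Fenchel, \"Uber Kr\"ummung und Windung geschlossener Raumkurven, Math. Ann. 101 (1929), 238--252.

\bibitem{FJM} G.~Friesecke, R.D.~James, S.~M\"uller, A theorem on geometric rigidity and the derivation of nonlinear plate theory from three-dimensional elasticity, Comm. Pure Appl. Math. 55 (2002), 1461--1506.

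\bibitem{GMV} M.~Gomez, D.E.~Moulton, D.~Vella, The shallow shell approach to Pogorelov's problem and the breakdown of `mirror buckling', Proc. R. Soc. A 472 (2016), 20150732; arXiv:1604.03686.

\bibitem{HV} P.~Hornung, I.~Vel\v ci\'c, Regularity of intrinsically convex $W^{2,2}$ surfaces and a derivation of a homogenized bending theory of convex shells, J. Math. Pures Appl. 115 (2018), 1--23.

\bibitem{KT} Th.~von K\'arm\'an, H.-S.~Tsien, The buckling of spherical shells by external pressure, J. Aeronaut. Sci. 7 (1939), 43--50.

\bibitem{KK} S.~Knoche, J.~Kierfeld, The secondary buckling transition: wrinkling of buckled spherical shells, Eur. Phys. J. E 37 (2014), 62; arXiv:1408.0946.

\bibitem{Kuiper} N.H.~Kuiper, On $C^1$-isometric imbeddings I, II, Indag. Math. 17 (1955), 545--556, 683--689.

\bibitem{LL} L.D.~Landau, E.M.~Lifshitz, Theory of Elasticity, 3rd ed., Pergamon, 1986.

\bibitem{Nash} J.~Nash, $C^1$ isometric imbeddings, Ann. of Math. 60 (1954), 383--396.

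\bibitem{PR} L.~Pauchard, S.~Rica, Contact and compression of elastic spherical shells: the physics of a `ping-pong' ball, Phil. Mag. B 78 (1998), 225--233.

\bibitem{Pog} A.V.~Pogorelov, Bendings of Surfaces and Stability of Shells, Amer. Math. Soc., 1988.

\bibitem{VM} A.~Vaziri, L.~Mahadevan, Localized and extended deformations of elastic shells, Proc. Natl. Acad. Sci. USA 105 (2008), 7913--7918.

\bibitem{Ven} S.C.~Venkataramani, Lower bounds for the energy in a crumpled elastic sheet---a minimal ridge, Nonlinearity 17 (2004), 301--312.

\bibitem{Z} V.A.~Zalgaller, Isometric imbedding of polyhedra, Dokl. Akad. Nauk SSSR 123 (1958), 599--601 (in Russian).

\bibitem{flat1} An upper bound $h^{2-\varepsilon}$ for the energy of a crumpled elastic sheet, cited in \cite{flat2}.

\bibitem{flat2} Sharp energy estimates for the elastic confinement problem, preprint, arXiv:2612.51065.

\end{thebibliography}

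\end{document}
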